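\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}

\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[Theorem]{\unskip}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\iso}{\cong}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Tor}{\mathsf{Tor}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Pic}{\mathsf{Pic}}
\newcommand{\gr}{\mathsf{gr}}
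\newcommand{\FM}{\mathsf{FM}}

\title{Formality of Lefschetz modules and the Fourier--Mukai transform
of differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Fourier--Mukai transforms of the sheaves of holomorphic
forms on the total space of a Lagrangian fibration with arbitrary
singular fibers. Outside an analytic subset which misses the zero
section, the transform of $\Omega^k$ is canonically the associated
graded of the $k$-th Hodge module in the decomposition theorem. We
deduce the Fourier--Mukai/decomposition correspondence conjectured by
Maulik, Shen and Yin, for all integrable systems. The main tool is a
formality criterion for dg modules whose cohomology satisfies hard
Lefschetz.
\end{abstract}

\section{Introduction}

\begin{para}\label{setup}
Let $(M,\sigma)$ be a holomorphic symplectic manifold of dimension $2n$
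and let $\pi:M\to B$ be a \emph{Lagrangian fibration}. By this we mean a
proper map onto a complex manifold of dimension $n$, whose fibers have
dimension $n$ and whose smooth fibers are Lagrangian. We assume given a
closed $(1,1)$-form $\omega$ on $M$ which is either a K\"ahler form, or
the first Chern form of a hermitian metric on a $\pi$-ample line bundle.
(The condition on the dimension of the fibers is then automatic,
by~\cite{Mat00}.) The manifold $M$ need not be compact, and the fibers
may be reducible or non-reduced. We shall work with the cartesian square
\[
\xymatrix{X=M\times_B T^*B \ar[r]^-{\mu}\ar[d]_-{\rho} & M\ar[d]^-{\pi}\\
T^*B\ar[r] & B.}
\]
These data give rise to two collections of coherent sheaves on $T^*B$.
One comes from the topology of $\pi$, the other from line bundles on its
fibers. Our goal is to prove that they agree.
\end{para}

\begin{para}
The first collection comes from the decomposition theorem
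\[ \R\pi_*\mathbf{Q}_M[n]\iso\bigoplus_{k=0}^{2n}P_k[-k]. \]
By the work of Saito~\cite{Sai88} each perverse sheaf $P_k$ underlies a
Hodge module. Thus the corresponding right $\mathscr D_B$-module has a
Hodge filtration, and its associated graded is a graded module over
$\Sym\,T_B$. We write $\cG_k$ for the resulting coherent sheaf on
$T^*B$. Its support is the singular support of $P_k$, a conical
Lagrangian subset.
\end{para}

\begin{para}\label{defL}
For the second collection choose local coordinates $t_1,\dots,t_n$ on
$B$, and let $y_1,\dots,y_n$ be the corresponding fiber coordinates on
$T^*B$. Let $v_i$ be the Hamiltonian vector field defined by
$\iota_{v_i}\sigma=\pi^*dt_i$. The expression
\[ \gamma=\sum_i y_i\,\iota_{v_i}\omega \]
does not depend on the coordinates, and defines a $\db$-closed
$(0,1)$-form on $X$. Let $\cL$ be the trivial smooth line bundle on $X$
with the holomorphic structure $\db+\gamma$. If $M_b$ is a smooth
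connected fiber, then $\cL|_{M_b\times T_b^*B}$ is the Poincar\'e bundle,
pulled back to the universal cover of the dual abelian variety. We
therefore regard
\[ \cF^{k,q}=R^q\rho_*(\mu^*\Omega^k_M\otimes\cL) \]
as the cohomology sheaves of the Fourier--Mukai transform of
$\Omega^k_M$, written in exponential coordinates.
\end{para}

\begin{para}
The idea that the two collections should be related is due to Maulik,
Shen and Yin~\cite{MSY}. They consider algebraic fibrations with a
section and with integral fibers, for which Arinkin and
Fedorov~\cite{AF} constructed a Fourier--Mukai functor. They conjecture
that the transform of $\Omega^k_M$ and the associated graded of $P_k$
are isomorphic on the formal neighborhood of the zero section
\cite[Conjectures 0.1 and 1.5]{MSY}. The cases $k=0$ and $k=2n$ follow
from~\cite{AF}. In~\cite{MSY} the transforms are shown to be
Cohen--Macaulay sheaves of dimension $n$, and the conjecture is proved
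when $\pi$ is smooth and when $M$ is an elliptic surface with nodal
fibers over a non-proper curve. An argument for cuspidal fibers is
sketched.
\end{para}

\begin{para}\label{schnell}
The closest result for arbitrary fibers is due to Schnell~\cite{Sch},
who established a linearized form of the conjecture together with the
perverse--Hodge symmetry of Shen and Yin~\cite{SY}. In his theorem the
Fourier--Mukai transform is replaced by the BGG correspondence, and
$\R\pi_*\Omega^k_M$ is replaced by its \emph{associated graded} for the
perverse filtration. This graded object is shown to be BGG dual to
$\cG_k$.

Passing to the associated graded discards extension data, and such data
are part of what the original conjecture is about. Indeed, $\cG_k$ is
invariant under scaling the fibers of $T^*B$, while $\cL$ has no such
symmetry. Even for nodal elliptic surfaces, the delicate step
in~\cite{MSY} is the matching of extensions.
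\end{para}

\begin{para}
One cannot expect an isomorphism on all of $T^*B$. For a smooth fiber
$M_b$ the sheaves $\cG_k$ are supported at the origin of $T_b^*B$, while
the transforms are supported on a whole lattice. To account for this,
let $\Lambda$ be the union of the supports of the $\cG_k$, let $Z$ be the
union of the supports of the $\cF^{k,q}$, and put
\[ Z'=\overline{Z\setminus\Lambda},\qquad U=T^*B\setminus Z'. \]
The set $Z'$ is analytic, being a union of irreducible components of
$Z$. The two collections cannot agree near any point of $Z'$. Our main
result says that this is the only obstruction, and that it never occurs
along the zero section.
\end{para}

\begin{Theorem}\label{main}
The following hold for every Lagrangian fibration and every $k$.
\begin{itemize}
\item[(1)] The open set $U$ contains the zero section of $T^*B$.
\item[(2)] On $U$ the sheaves $\cF^{k,q}$ vanish for $q\neq n$, and the
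non-zero stalks of $\cF^{k,n}$ are Cohen--Macaulay of dimension $n$.
\item[(3)] The forms $\sigma$ and $\omega$ determine a canonical
isomorphism
\[ \cF^{k,n}|_U\iso\cG_k|_U. \]
\end{itemize}
\end{Theorem}

\begin{para}
Derived restriction to the zero section gives
$\R\pi_*\Omega^k_M[n]\iso\gr^F\mathsf{DR}(P_k)$. This formula is known
from~\cite{Sch}, and for $k=0$ from Matsushita's
theorem~\cite{Mat05}. Away from the zero section we obtain a coherent
description of the microlocal invariants of each individual $P_k$. For
$\xi\in T^*_bB$ write $\cL_\xi$ for the line bundle induced by $\cL$ on
the scheme-theoretic fiber $M_b$.
\end{para}

\begin{Corollary}\label{micro}
The characteristic cycle of $P_k$ is the closure of the cycle of
$\cF^{k,n}|_U$. For $\xi\in U\cap T_b^*B$ we have
\[ H^{n-j}(M_b,\Omega^k_M|_{M_b}\otimes\cL_\xi)\iso
\Tor_j^{\cO_{T^*B,\xi}}(\cG_{k,\xi},\C), \]
and $\xi$ lies in the singular support of $P_k$ if and only if there is
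a non-zero map $\cL_\xi\to\Omega^k_M|_{M_b}$.
\end{Corollary}

\begin{para}\label{intsys}
Our principal application is to the setting of~\cite{MSY}. An
\emph{integrable system} is an algebraic Lagrangian fibration which is
projective, has integral fibers, and has a section $s$. In this case
$J=\Pic^0(M/B)$ is smooth over $B$, and $M\times_BJ$ carries a universal
line bundle $\cP$, trivial along $s$ and along the zero section of $J$.
With $q_M$, $q_J$ denoting the projections, the Fourier--Mukai functor is
\[ \FM(E)=\R q_{J*}(q_M^*E\otimes\cP^\vee)\otimes(\Omega^n_B)^{-1}[n]. \]
A $\pi$-ample line bundle $\Theta$ identifies the Lie algebra of $J/B$
with $T^*B$, and so gives a holomorphic map $\exp:T^*B\to J$. Its
completion along the zero sections is an isomorphism of formal schemes.
We denote both of these formal schemes by $\hat B$. As in~\cite{MSY},
$\gr(P_k)$ stands for the associated graded of the \emph{left}
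$\mathscr D_B$-module of $P_k$.
\end{para}

\begin{Theorem}[Fourier--Mukai/decomposition correspondence]\label{msy}
For every integrable system, every $\pi$-ample $\Theta$, and every $k$,
there is an isomorphism of algebraic coherent sheaves
\[ \FM(\Omega^k_M)|_{\hat B}\iso\gr(P_k)|_{\hat B}. \]
Moreover $\exp^*\FM(\Omega_M^k)$ and $\gr(P_k)$ are isomorphic as
analytic sheaves on the complement of a closed analytic subset of $T^*B$
disjoint from the zero section.
\end{Theorem}

\noindent
The first assertion is the conjecture of Maulik, Shen and Yin.

\begin{para}
The proof of Theorem~\ref{main} has two parts. The sheaves $\cG_k$ are
computed by the derived intersection of $X\to T^*M$ with the zero
section. The line bundle $\cL$ turns out to be trivial on this derived
intersection, and this yields a spectral sequence from the $\cF^{k,q}$
to the $\cG_k$. We then force it to degenerate by showing that its first
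page and its abutment are abstractly isomorphic, after completion at any
point of the zero section.

For the second part we use two symmetries, one attached to $\sigma$ and
one to $\omega$. This idea, and the operators on differential forms that
go with it, are taken from~\cite{Sch}. The symmetry attached to $\omega$
comes from the relative hard Lefschetz theorem, so a priori it exists
only on cohomology. We lift it to the level of dg modules by a formality
criterion (Proposition~\ref{formal}), whose proof adapts Deligne's
degeneration argument~\cite{Del}. The description of families of line
bundles by operators of the form $\db+\gamma$ follows Green and
Lazarsfeld~\cite{GL}.
\end{para}

\begin{para}
Section~\ref{sec:back} fixes notation and states the facts we need about
Hodge modules and direct images. Section~\ref{sec:proof} contains the
formality criterion and the proofs of Theorem~\ref{main} and
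Corollary~\ref{micro}. In Section~\ref{sec:app} we compare $\cL$ with the
Poincar\'e bundle and deduce Theorem~\ref{msy}.
\end{para}

\begin{para}
\textbf{Conventions.} The ground field is $\C$. Sections~\ref{sec:back}
and~\ref{sec:proof} take place in the analytic category. Signs are
governed by the total degree of differential forms. A representation of
$\SL_2$ is a direct sum, possibly infinite, of finite dimensional
algebraic representations. We grade it by weight, and we write $e$ for
the raising operator, which has degree two.
\end{para}

\section{Background on Lagrangian fibrations}\label{sec:back}

In this section we recall three families of operators on the Dolbeault
complex of $M$. We explain how one of them computes the sheaves $\cG_k$,
and how another computes the completions of the sheaves $\cF^{k,q}$.

\begin{para}\label{ops}
Fix $b\in B$ and coordinates $t_i$ near $b$, and put $A=\cO_{B,b}$. Let
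$N=\bigoplus N^{p,q}$ be the space of germs of smooth forms on $M$ along
$\pi^{-1}(b)$. With the differential $\db$ it is a complex of
$A$-modules. Consider the odd $A$-linear operators
\[ \alpha_i=\pi^*dt_i\wedge-,\qquad \beta_i=\iota_{v_i},\qquad
\gamma_i=(\iota_{v_i}\omega)\wedge- \]
of bidegrees $(1,0)$, $(-1,0)$ and $(0,1)$.

They anticommute with $\db$, because $dt_i$ and $v_i$ are holomorphic
and $\db\omega=0$. They also anticommute with one another. Indeed, the
only anticommutators which are not obviously zero are the functions
$\pi^*dt_i(v_j)$ and $\omega(v_i,v_j)$. The first vanishes since the
general fiber is Lagrangian, and the second since $\omega$ has type
$(1,1)$. Finally, the operator $e=-\omega\wedge-$ satisfies
\begin{equation}\label{comm}
[e,\db]=[e,\alpha_i]=[e,\gamma_i]=0,\qquad [e,\beta_i]=\gamma_i.
\end{equation}
\end{para}

\begin{para}\label{star}
For a $(1,0)$-form $\phi$ define $v_\phi$ by $\iota_{v_\phi}\sigma=\phi$.
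The \emph{symplectic star} is the isomorphism of holomorphic bundles
\[ *:\Omega^p_M\to\Omega^{2n-p}_M,\qquad
*(\phi_1\wedge\dots\wedge\phi_p)=
\iota_{v_{\phi_1}}\cdots\iota_{v_{\phi_p}}\sigma^n. \]
Extend it to $N$ by $*(\psi\wedge\theta)=(*\psi)\wedge\theta$, for $\psi$
of type $(p,0)$ and $\theta$ of type $(0,q)$. The extension is
$A$-linear and bijective. It commutes with $\db$, since $p$ and $2n-p$
have the same parity, and by construction $*\,\alpha_i=\beta_i\,*$.
\end{para}

\begin{para}\label{saito}
The cotangent map $X\to T^*M$ is given by the section
$\tau=\sum_i y_i\,\pi^*dt_i$ of $\mu^*\Omega^1_M$. Its Koszul complex
\[ \cK=\big(\mu^*\Omega^\bullet_M,\ \tau\wedge-\big), \]
placed in degrees $0,\dots,2n$, is up to a shift the structure complex
of the derived intersection $X\times^R_{T^*M}M$.

We need two consequences of the direct image theorem for Hodge modules.
For projective morphisms this theorem is~\cite[Th\'eor\`eme
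5.3.1]{Sai88}, and for K\"ahler morphisms see~\cite{Sai90,Moc}. An
account in terms of differential forms can be found in~\cite{Sch}.
\begin{itemize}
\item[--] \emph{Strictness.} For every integer $k$ the associated graded
of the right $\mathscr D_B$-module of $P_k$ is the coherent
$\Sym\,T_B$-module
\[ R^{n+k}\pi_*\big(\Omega_M^\bullet\otimes\pi^*\Sym\,T_B,\
\tau\wedge-\big). \]
(Here $P_k=0$ unless $0\le k\le 2n$.) By flat base change,
$\cG_k=R^{n+k}\rho_*\cK$.
\item[--] \emph{Relative hard Lefschetz.} For $i\ge0$, wedge product with
$\omega^i$ maps the above module for $k=n-i$ isomorphically onto the one
for $k=n+i$.
\end{itemize}
In the notation of~(\ref{ops}), the stalks at $b$ of these modules are
the cohomology modules of the complex
$(N[y_1,\dots,y_n],\ \db+\sum y_i\alpha_i)$.
\end{para}

\begin{para}\label{perfect}
The map $\pi$ is flat, because it is a map between manifolds with fibers
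of the expected dimension. Hence $\rho$ is proper and flat, with fibers
of dimension $n$. By Grauert's theorems the stalk of
$\R\rho_*(\mu^*\Omega^p_M\otimes\cL)$ at any point is represented by a
complex of finite free modules in degrees $0,\dots,n$, and this complex
is compatible with base change.
\end{para}

\begin{para}\label{twist}
Let $I=(y_1,\dots,y_n)$. Suppose that $(T,d)$ is a $\mathbf Z/2$-graded
complex of $A$-modules, and that $\epsilon_1,\dots,\epsilon_n$ are odd
$A$-linear operators on $T$ which anticommute with $d$ and with each
other. We define an $A[[y]]$-module
\[ H_\epsilon(T)=\varprojlim_j\,
H\Big(T\otimes\C[y]/I^j,\ d+\sum_i y_i\epsilon_i\Big), \]
where $H$ denotes total cohomology. A quasi-isomorphism which commutes
with the $\epsilon_i$ induces an isomorphism on $H_\epsilon$, as one sees
by filtering each term by the powers of $I$.

Let $O$ be the local ring of $T^*B$ at $(b,0)$. Its $I$-adic completion
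is $A[[y]]$, which is faithfully flat over $O$. We use a hat for the
$I$-adic completion of the stalk at $(b,0)$ of a coherent sheaf.
\end{para}

\begin{Lemma}\label{complete}
There are isomorphisms of $A[[y]]$-modules
\[ H_\alpha(N)\iso\bigoplus_k\hat\cG_k,\qquad
H_\gamma(N)\iso\bigoplus_{p,q}\hat\cF^{p,q}. \]
\end{Lemma}

\begin{proof}
If $C$ is a complex of finite free modules over a noetherian ring, the
Artin--Rees lemma shows that $\varprojlim H^q(C/I^jC)$ is the $I$-adic
completion of $H^q(C)$.

The complex $(N[y],\db+\sum y_i\alpha_i)$ is bounded and has finitely
generated cohomology over $A[y]$. So it receives a quasi-isomorphism from
a bounded above complex of finite free $A[y]$-modules. Both complexes are
termwise free over $\C[y]$, so the map remains a quasi-isomorphism modulo
$I^j$. The first isomorphism now follows from~(\ref{saito}).

Locally on $M$ we can solve $\db g_i=\iota_{v_i}\omega$, and then
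$\exp(-\sum y_ig_i)$ is a holomorphic frame of $\cL$. Hence the smooth
$(p,\bullet)$-forms on $M$ with coefficients in $\C[y]/I^j$, with
differential $\db+\sum y_i\gamma_i$, form a fine resolution of
$\mu^*\Omega^p_M\otimes\cL/I^j\cL$. These resolutions are compatible as
$j$ varies. The second isomorphism follows by applying the first
paragraph to the complexes in~(\ref{perfect}).
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

We begin with the formality criterion, which is pure algebra. It rests on
the following observation, the heart of the argument in~\cite{Del}.

\begin{Lemma}\label{deligne}
Let $f:V\to V'$ be a linear map of degree $-j$ between representations of
$\SL_2$, and assume that $f$ commutes with $e$. If $j>0$ then $f=0$. If
$j=0$ then $f$ is equivariant.
\end{Lemma}

\begin{proof}
As a $\C[e]$-module $V$ is generated by primitive vectors, that is, by
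vectors $u$ of weight $-m\le0$ with $e^{m+1}u=0$. For such $u$ the vector
$f(u)$ has weight $-m-j$ and is killed by $e^{m+1}$. If $j>0$ it is zero,
because $e^{m+j}$ is injective in weight $-m-j$. If $j=0$ it is primitive
of weight $-m$, and so $f$ is equivariant on the subrepresentation
generated by $u$.
\end{proof}

\begin{Proposition}\label{formal}
Let $R$ be a $\C$-algebra on which $\SL_2$ acts by automorphisms, with
finitely many weights. Regard $R$ as a dg algebra, graded by weight and
with zero differential. Let $K$ be a dg $R$-module whose cohomology $H$
is bounded, and let $e:K\to K$ be a $\C$-linear chain map of degree two.
Assume that
\begin{itemize}
\item[--] $e(ru)=e(r)u+r\,e(u)$ for $r\in R$ and $u\in K$;
\item[--] $e^i:H^{-i}\to H^i$ is an isomorphism for every $i\ge0$.
\end{itemize}
Then $H$ is an $\SL_2$-equivariant $R$-module, and $K$ is formal. More
precisely, there is a quasi-isomorphism of dg $R$-modules $Q\to K$, where
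$Q$ is the total complex of an $\SL_2$-equivariant free resolution of $H$.
\end{Proposition}

\begin{proof}
The Lefschetz decomposition makes $H$ a representation of $\SL_2$ with
the given grading and raising operator. The multiplication
$R\otimes H\to H$ has degree zero and commutes with $e$, so it is
equivariant by Lemma~\ref{deligne}. It follows that the bar resolution
\[ \cdots\to R\otimes W_1\to R\otimes W_0\to H,\qquad
W_s=R^{\otimes s}\otimes H, \]
is equivariant. (All tensor products are over $\C$.) Let
$Q=\bigoplus_s(R\otimes W_s)[s]$ be its total complex. The cohomology of
$Q$ is $H$, represented by the cycles $1\otimes h\in R\otimes W_0$.

Consider the complex
\[ C=\Hom_R(Q,K)=\prod_{s\ge0}\Hom_\C(W_s[s],K), \]
the product being taken degreewise. Let $F^sC$ be the product of the
factors of index at least $s$. This is a complete filtration by
subcomplexes. Its spectral sequence has
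\[ E_1^{s,t}=\Hom^t_\C(W_s,H),\qquad E_2^{s,t}=\Ext_R^{s,t}(H,H),\qquad
d_r:E_r^{s,t}\to E_r^{s+r,\,t+1-r}. \]

For fixed $s$ the Lie algebra $\mathfrak{sl}_2$ acts on
$\bigoplus_tE_1^{s,t}$, with $E_1^{s,t}$ as the space of weight $t$. Only
finitely many weights occur, so this is a representation of $\SL_2$. The
differential $d_1$ is equivariant, and hence $\bigoplus_tE_2^{s,t}$ is a
representation as well.

If $f\in C$, then $ef-fe$ is again $R$-linear, because $e$ obeys the same
Leibniz rule on $Q$ and on $K$. Thus $f\mapsto ef-fe$ is a filtered chain
map of degree two from $C$ to itself. It induces the raising operator on
$E_1$, and it commutes with every $d_r$. Suppose that $r\ge2$ and that
$d_2,\dots,d_{r-1}$ vanish, so that $E_r=E_2$. Then $d_r$ is a map of
degree $1-r<0$ between representations which commutes with $e$. By
Lemma~\ref{deligne} it vanishes. So the spectral sequence degenerates at
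$E_2$.

We now lift the identity of $H$, an element of $E_2^{0,0}$, to a cycle in
$C$. Represent it by $z_2\in C^0$ with $dz_2\in F^2C$. Suppose that
$z_r\in C^0$ satisfies $dz_r\in F^rC$, where $r\ge2$. The cycle $dz_r$
defines a class in $E_2^{r,1-r}=E_r^{r,1-r}$. This class is $d_r[z_r]=0$,
and its vanishing on the page $E_2$ means that
\[ dz_r\in d(F^{r-1}C)+F^{r+1}C. \]
We can therefore find $z_{r+1}\equiv z_r$ modulo $F^{r-1}C$ with
$dz_{r+1}\in F^{r+1}C$. By completeness the $z_r$ converge to a cycle
$z\in C^0$, and $z\equiv z_2$ modulo $F^1C$. Thus $z:Q\to K$ is a map of
dg $R$-modules which induces the identity of $H$.
\end{proof}

\noindent
The map $Q\to K$ need not commute with $e$, and we shall not need it to.
We now return to the setting of~(\ref{ops}).

\begin{Proposition}\label{local}
At every point $(b,0)$ of the zero section there is an isomorphism of
$A[[y]]$-modules
\[ \bigoplus_{p,q}\hat\cF^{p,q}\iso\bigoplus_k\hat\cG_k. \]
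\end{Proposition}

\begin{proof}
The symplectic star gives $H_\alpha(N)\iso H_\beta(N)$. By
Lemma~\ref{complete} it remains to prove that
$H_\beta(N)\iso H_\gamma(N)$.

Introduce auxiliary variables $x_1,\dots,x_n$ of degree zero, and set
\[ K=\Big(N[x],\ \db+\sum_ix_i\alpha_i\Big),\qquad
R=A[x]\otimes\textstyle\bigwedge(\beta_1,\gamma_1,\dots,\beta_n,\gamma_n). \]
Here $N^{p,q}$ is placed in degree $p+q-2n$, and the exterior generators
$\beta_i$ and $\gamma_i$ have degrees $-1$ and $1$. By~(\ref{ops}), $K$
is a dg $R$-module. Let $\SL_2$ act trivially on $A[x]$, and on each
plane $\langle\beta_i,\gamma_i\rangle$ by the standard representation,
with $e(\beta_i)=\gamma_i$. The operator $e=-\omega\wedge-$ on $K$
satisfies the first hypothesis of Proposition~\ref{formal}
by~\eqref{comm}. It satisfies the second by relative hard
Lefschetz~(\ref{saito}). We obtain a quasi-isomorphism $Q\to K$ as in
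that proposition.

Both $Q$ and $K$ are termwise free over $\C[x]$. Dividing by
$x_1,\dots,x_n$ one at a time and using the five lemma, we get a
quasi-isomorphism
\[ \bar Q=Q/(x)Q\longrightarrow K/(x)K=(N,\db). \]
It is $A$-linear and commutes with the $\beta_i$ and the $\gamma_i$.

Choose $w\in\SL_2$ with $w(\beta_i)=\gamma_i$ for all $i$. It acts on
$\bar Q$ by an $A$-linear automorphism which preserves parity, commutes
with the differential, and satisfies $w\circ\beta_i=\gamma_i\circ w$.
By~(\ref{twist}) we conclude that
\[ H_\beta(N)\iso H_\beta(\bar Q)\iso H_\gamma(\bar Q)\iso H_\gamma(N).
\qedhere \]
\end{proof}

\noindent
This isomorphism is local, formal, and depends on many choices. The next
proposition will allow us to replace it by a canonical one.

\begin{Proposition}\label{spectral}
The forms $\sigma$ and $\omega$ determine an isomorphism
$\cK\iso\cK\otimes\cL$ in the derived category of $X$. Consequently there
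is a spectral sequence of coherent sheaves on $T^*B$
\[ E_1^{p,q}=\cF^{p,q}\ \Longrightarrow\ \cG_{p+q-n}. \]
\end{Proposition}

\begin{proof}
Let $\cA$ be the sheaf of smooth $(0,\bullet)$-forms on $X$. The
Dolbeault resolutions of $\cK$ and $\cK\otimes\cL$ have the same
underlying sheaf, the graded commutative algebra
$\mu^*\Omega_M^\bullet\otimes\cA$. Their differentials are $\db+\tau$ and
$\db+\tau+\gamma$, where $\tau$ and $\gamma$ act by left multiplication.

Let $\nu$ be the even $\cA$-linear derivation of this algebra such that
\[ \nu(\phi)=\iota_{v_\phi}\omega\qquad\text{for }\phi\in\Omega^1_M. \]
It is nilpotent, since it lowers the holomorphic degree. The commutator
$[\db,\nu]$ is a derivation which vanishes on $\cA$. It also vanishes on
holomorphic one-forms $\phi$, since $\iota_{v_\phi}\omega$ is
$\db$-closed. Hence $[\db,\nu]=0$. We have $\nu(\tau)=\gamma$ and
$\nu(\gamma)=0$, and therefore
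\[ \exp(\nu)\circ(\db+\tau)\circ\exp(-\nu)=\db+\tau+\gamma. \]
So $\exp(\nu)$ is an $\cO_X$-linear isomorphism between the two
resolutions. Together with~(\ref{saito}) it gives
$R^{n+k}\rho_*(\cK\otimes\cL)\iso\cG_k$. The spectral sequence is the one
associated with the stupid filtration of $\cK\otimes\cL$.
\end{proof}

\begin{Lemma}\label{algebra}
Let $S$ be a regular local ring.
\begin{itemize}
\item[(1)] Let $C$ be a complex of finite free $S$-modules in degrees
$0,\dots,n$, whose cohomology is supported in codimension at least $n$.
Then $H^q(C)=0$ for $q\neq n$, and $H^n(C)$ is either zero or
Cohen--Macaulay of codimension $n$.
\item[(2)] Let $F$ be a finite Cohen--Macaulay $S$-module, and let $d$ be
an endomorphism of $F$ with $d^2=0$. If $\ker d/\operatorname{im}d$ is
isomorphic to $F$, then $d=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (1) is a standard form of the acyclicity lemma. If $\mathfrak a$ is
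the annihilator of $H^\bullet(C)$, then $C\iso\R\Gamma_{\mathfrak a}C$.
The latter has no cohomology below degree $n$, because
$H^i_{\mathfrak a}(S)=0$ for $i<n$. Thus $H^n(C)$ has projective dimension
at most $n$ and codimension at least $n$, which gives the last assertion.

For (2), localize at a minimal prime of the support of $F$. There the
length of $\ker d/\operatorname{im}d$ is the length of $F$ minus twice
the length of $\operatorname{im}d$. So $\operatorname{im}d$ vanishes at
all such primes. As it is a submodule of $F$, and $F$ has no embedded
primes, it is zero.
\end{proof}

\noindent
We can now prove Theorem~\ref{main}, which we recall in condensed form.

\begin{Theorem}
The open set $U$ contains the zero section. On $U$ the sheaves
$\cF^{k,q}$ vanish for $q\ne n$, while $\cF^{k,n}$ is Cohen--Macaulay of
dimension $n$ and canonically isomorphic to $\cG_k$.
\end{Theorem}

\begin{proof}
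By Proposition~\ref{local} and the faithful flatness of $O\to A[[y]]$,
the stalks of $\bigoplus\cF^{p,q}$ and $\bigoplus\cG_k$ at $(b,0)$ have
the same annihilator. So $Z$ and $\Lambda$ agree near every point of the
zero section. This proves part (1) of Theorem~\ref{main}.

On $U$ all the $\cF^{p,q}$ are supported on $\Lambda$, which has
codimension $n$. Part (2) follows from~(\ref{perfect}) and
Lemma~\ref{algebra}(1).

Consequently, on $U$ the spectral sequence of Proposition~\ref{spectral}
has a single non-zero row,
\[ \cF^{0,n}\xrightarrow{d_1}\cF^{1,n}\xrightarrow{d_1}\cdots
\xrightarrow{d_1}\cF^{2n,n}, \]
and it identifies the $k$-th cohomology sheaf of this row with $\cG_k$.
To prove part (3) we must show that $d_1=0$ on $U$.

Put $\cF=\bigoplus_p\cF^{p,n}|_U$. At a point of the zero section the
module $\hat\cF$ is Cohen--Macaulay. Its cohomology with respect to $d_1$
is $\bigoplus\hat\cG_k$, which is isomorphic to $\hat\cF$ by
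Proposition~\ref{local}. Lemma~\ref{algebra}(2) and faithful flatness
show that $d_1$ vanishes on the stalk. Hence the support $Y$ of the image
of $d_1:\cF\to\cF$ is disjoint from the zero section.

On the other hand, this image is a subsheaf of a Cohen--Macaulay sheaf of
dimension $n$. So $Y$ is a union of irreducible components of
$\Lambda\cap U$. Every irreducible component $\Lambda_i$ of $\Lambda$ is
closed and stable under scaling, so it meets the zero section. It follows
that $\Lambda_i\cap Z'$ is a proper analytic subset of $\Lambda_i$, and
that $\Lambda_i\cap U$ is irreducible and meets the zero section. The
sets $\Lambda_i\cap U$ are the irreducible components of $\Lambda\cap U$,
and none of them can lie in $Y$. Therefore $Y$ is empty.
\end{proof}

\begin{para}
We deduce Corollary~\ref{micro}. The characteristic cycle of $P_k$ is the
cycle of $\cG_k$, and we have just seen that each of its components meets
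$U$. This gives the first assertion. On $U$ we have
$\R\rho_*(\mu^*\Omega^k_M\otimes\cL)\iso\cG_k[-n]$, and base change to the
point $\xi$ gives the second. In particular $\xi$ lies in the support of
$\cG_k$ exactly when $H^n(M_b,\Omega^k_M|_{M_b}\otimes\cL_\xi)\ne0$. The
fiber $M_b$ is a local complete intersection with trivial dualizing
sheaf, and $\sigma$ makes $\Omega^k_M$ self-dual. By Serre duality this
group is dual to $\Hom(\cL_\xi,\Omega^k_M|_{M_b})$.
\end{para}

\section{Applications to integrable systems}\label{sec:app}

Two things remain to be done in order to obtain Theorem~\ref{msy}. We
must choose $\omega$ so that $\cL$ is normalized along the section, and
we must make sure that the isomorphism on $\hat B$ is algebraic even when
$B$ is not proper.

\begin{para}\label{facts}
Let $\pi:M\to B$ be an integrable system as in~(\ref{intsys}). We use the
following results of Arinkin and Fedorov~\cite{AF}, in the form recalled
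in~\cite[Sections 0.2 and 1]{MSY}. The smooth locus $M^{\mathrm{sm}}$ of
$\pi$ is a commutative group scheme over $B$ with zero section $s$. The
group $J$ is smooth over $B$, so its Lie algebra $R^1\pi_*\cO_M$ is
locally free. The homomorphism
\[ \kappa_\Theta:M^{\mathrm{sm}}\to J,\qquad
a\mapsto t_a^*\Theta\otimes\Theta^{-1}, \]
is \'etale. The Hamiltonian vector fields identify $T^*B$ with the Lie
algebra of $M^{\mathrm{sm}}$, and $d\kappa_\Theta$ identifies the latter
with the Lie algebra of $J$. This is the identification used to define
$\exp:T^*B\to J$.

For $\lambda\in\C^*$ put $\exp_\lambda(\xi)=\exp(\lambda\xi)$. Since
$\cG_k$ comes from a graded module, it is isomorphic to its pull-back
under any scaling of $T^*B$. The change from right to left
$\mathscr D$-modules therefore gives
$\gr(P_k)\iso\cG_k\otimes(\Omega^n_B)^{-1}$. For the same reason we may
replace $\exp$ by any $\exp_\lambda$ in either assertion of
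Theorem~\ref{msy}.
\end{para}

\begin{Lemma}\label{symmetric}
There is a $\pi$-ample line bundle $\Theta'$, numerically equivalent to
$\Theta^2$ on every fiber, whose Atiyah class in $H^1(M,\Omega^1_M)$ maps
to zero in $H^1(B,s^*\Omega^1_{M/B})$.
\end{Lemma}

\begin{proof}
All fibers are reduced and the general one is smooth, so the complement
of $M^{\mathrm{sm}}$ has codimension at least two. Hence
$[-1]^*(\Theta|_{M^{\mathrm{sm}}})$ extends to a line bundle $\Theta^-$ on
$M$. The bundle $\Theta^-\otimes\Theta^{-1}$ is numerically trivial on
the smooth fibers, which are abelian varieties. For a flat projective
family with integral fibers the numerically trivial classes form an open
and closed subscheme of the Picard scheme~\cite[Theorem 9.6.16]{Kle}. So
$\Theta^-\otimes\Theta^{-1}$ is numerically trivial on all fibers, and
$\Theta'=\Theta\otimes\Theta^-$ is $\pi$-ample.

The restriction of $\Theta'$ to $M^{\mathrm{sm}}$ is invariant under
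$[-1]$. This involution fixes $s$ and acts by $-1$ on
$s^*\Omega^1_{M/B}$. The image of the Atiyah class therefore equals its
own negative.
\end{proof}

\begin{para}\label{classc}
From now on $\omega$ is a first Chern form of $\Theta'$. Let
$c\in H^1(M,\pi^*T_B)$ be the image of the Atiyah class of $\Theta'$ under
the map
\[ \Omega^1_M\to\pi^*T_B,\qquad
\phi\mapsto\sum_i\phi(v_i)\,\partial/\partial t_i. \]
This map factors through $\Omega^1_{M/B}$, so $s^*c=0$ by
Lemma~\ref{symmetric}. Viewed as a $(0,1)$-form on $M$ with values in
$\pi^*T_B$, the form $\gamma$ represents a non-zero constant multiple of
$c$.

Recall two classical facts about an abelian variety. Up to a universal
non-zero constant, $d\kappa_\Theta$ is contraction with the Atiyah class
of $\Theta$. The exponential map of $\Pic^0$ sends the class of an
additive cocycle $(g_{uv})$ to the class of $(\exp g_{uv})$. It follows
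that, on all smooth fibers, the family of line bundles
$\exp^*\cP^\vee$ is obtained by exponentiating one and the same non-zero
multiple of $c$.
\end{para}

\begin{Lemma}\label{analytic}
There is $\lambda\in\C^*$ such that $\exp_\lambda^*\cP^\vee\iso\cL$ as
holomorphic line bundles on $X$.
\end{Lemma}

\begin{proof}
By~(\ref{classc}) we can choose $\lambda$ so that
$E=\exp_\lambda^*\cP\otimes\cL$ is trivial on all smooth fibers of $\rho$.
By semicontinuity both $E$ and $E^{-1}$ have a non-zero section on every
fiber. The fibers are integral, so $E$ is trivial on each of them.
Grauert's theorem then shows that $E$ is the pull-back of a line bundle
on $T^*B$. Restricting to the section $s$ identifies that line bundle
with $s^*\cL$. Since $s^*c=0$, we have $s^*\gamma=\db g$ for a smooth
function $g$ on $T^*B$, and $\exp(-g)$ trivializes $s^*\cL$.
\end{proof}

\begin{para}\label{algmodel}
We now repeat the construction of Proposition~\ref{spectral} in the
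Zariski topology. By the Jouanolou--Thomason device
\cite[Proposition 4.4]{Wei} there is a torsor $f:\tilde M\to M$ under a
vector bundle, with $\tilde M$ affine. Put
$\cA=(f_*\Omega^\bullet_{\tilde M/M},D)$, where $D$ is the relative de
Rham differential. Locally on $M$ this commutative dg algebra is the
tensor product of $\cO_M$ with the polynomial de Rham algebra of an
affine space. Hence it resolves $\cO_M$. Since $\tilde M$ is affine, the
Atiyah class of $\Theta'$ is represented by a $D$-closed global section
$\omega'$ of $\Omega^1_M\otimes\cA^1$.

Let $\hat\rho:\hat X\to\hat B$ be the completion of $\rho$ along the zero
section, and put $\gamma'=\sum y_i\,\iota_{v_i}\omega'$. The complex
\[ \Big(\prod_{r\ge0}\cA\otimes\pi^*\Sym^rT_B,\ D+\gamma'\Big) \]
resolves an algebraic line bundle $\cL'$ on $\hat X$. Its local frames are
$\exp(-\sum y_ig_i)$, where $Dg_i=\iota_{v_i}\omega'$. The proof of
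Proposition~\ref{spectral} uses only that $\cA$ is a commutative dg
algebra and that $\omega$ is a cocycle. With $D$ and $\omega'$ in place of
$\db$ and $\omega$ it gives
$\cK|_{\hat X}\iso\cK|_{\hat X}\otimes\cL'$.

The formula for $\cG_k$ in~(\ref{saito}) holds algebraically, and proper
direct images commute with completion \cite[Th\'eor\`eme 4.1.5]{EGA}. We
obtain a spectral sequence of algebraic coherent sheaves on $\hat B$,
\begin{equation}\label{algss}
E_1^{p,q}=R^q\hat\rho_*(\Omega^p_M\otimes\cL')\ \Longrightarrow\
\cG_{p+q-n}|_{\hat B}.
\end{equation}
\end{para}

\begin{Lemma}\label{formalP}
There is $\lambda'\in\C^*$ such that $\exp_{\lambda'}^*\cP^\vee\iso\cL'$
as algebraic line bundles on $\hat X$.
\end{Lemma}

\begin{proof}
Taking logarithms of transition functions, we see that line bundles on
$\hat X$ with a trivialization on $M$ are classified by
\[ \prod_{r\ge1}H^1(M,\pi^*\Sym^rT_B). \]
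The class of $\cL'$ is $(\pm c,0,0,\dots)$.

Since $\pi_*\cO_M=\cO_B$, the Leray spectral sequence shows that an
element of the $r$-th factor is determined by its pull-back along $s$
together with its image in $H^0(B,R^1\pi_*\cO_M\otimes\Sym^rT_B)$. As
$R^1\pi_*\cO_M$ is locally free, that image is in turn determined by the
restrictions to the smooth fibers. For a suitable $\lambda'$ the classes
of our two line bundles agree on the smooth fibers, by~(\ref{classc}).
Both classes pull back to zero along $s$, because $s^*c=0$ and $\cP$ is
normalized.
\end{proof}

\noindent
This gives Theorem~\ref{msy}, which we state once more.

\begin{Theorem}
For every integrable system there is an algebraic isomorphism
$\FM(\Omega^k_M)|_{\hat B}\iso\gr(P_k)|_{\hat B}$. There is also an
analytic isomorphism $\exp^*\FM(\Omega^k_M)\iso\gr(P_k)$ outside a closed
analytic subset of $T^*B$ disjoint from the zero section.
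\end{Theorem}

\begin{proof}
The map $\exp_\lambda$ is a local isomorphism. By Lemma~\ref{analytic},
relative GAGA and base change,
\[ \exp_\lambda^*\FM(\Omega^k_M)\iso
\R\rho_*(\mu^*\Omega^k_M\otimes\cL)\otimes(\Omega^n_B)^{-1}[n]. \]
Theorem~\ref{main} identifies the right hand side with $\gr(P_k)$ on $U$.
In view of~(\ref{facts}) this proves the analytic assertion.

By Lemma~\ref{formalP} and \cite[Th\'eor\`eme 4.1.5]{EGA}, the term
$E_1^{p,q}$ of~\eqref{algss} is the pull-back under $\exp_{\lambda'}$ of
the completion of $R^qq_{J*}(q_M^*\Omega^p_M\otimes\cP^\vee)$. Fix a
closed point of $\hat B$, and complete all stalks at its maximal ideal.
These completions are the same in the algebraic and analytic categories.
So the analytic assertion shows that $E_1^{p,q}=0$ for $q\ne n$, and that
the completed stalk of $\bigoplus_pE_1^{p,n}$ is Cohen--Macaulay and
isomorphic to that of $\bigoplus_k\cG_k$.

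By~\eqref{algss} the latter module is also the cohomology of the former
with respect to $d_1$. Lemma~\ref{algebra}(2) shows that $d_1$ vanishes at
our point. Since the point was arbitrary, $d_1=0$, and~\eqref{algss} gives
an algebraic isomorphism $E_1^{k,n}\iso\cG_k|_{\hat B}$. Tensoring with
$(\Omega^n_B)^{-1}$ and rescaling as in~(\ref{facts}) completes the proof.
\end{proof}

\end{document}
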